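\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Global solutions of the degenerate Zakharov system]{Global solutions and the subsonic limit for a system describing laser-plasma interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global existence and scattering for the degenerate Zakharov system in three dimensions. Small laser pulses are global for every sound speed. For large sound speed, pulses of any size are global and follow the cubic Schr\"odinger equation, provided that the Schr\"odinger solution scatters and its restrictions to transverse lines have no Zakharov--Shabat eigenvalues or spectral singularities. One eigenvalue on one line causes exponential instability. For non-negative beam profiles the threshold is reached when a line integral of the amplitude equals $\pi$.
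\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A laser beam travelling through a plasma in the direction $z$ is described, in the paraxial approximation, by the \emph{degenerate Zakharov system}
\begin{equation}\label{eq:dZ}
i(\partial_t+\partial_z)E+\Delta E=nE,\qquad \alpha^{-2}\partial_t^2n-\Delta n=\Delta|E|^2,
\end{equation}
where $(t,x,z)\in[0,T]\times\R^2\times\R$, see \cite{SS99,CC04}. The complex function $E$ is the envelope of the beam, the real function $n$ is the density fluctuation, and $\alpha\ge1$ is the sound speed. Throughout, $\Delta$, $\nabla$ and $D=-i\nabla$ act only on the two transverse variables. In the subsonic limit $\alpha\to\infty$ one formally has $n=-|E|^2$, which leads to
\begin{equation}\label{eq:NLS}
i(\partial_t+\partial_z)u+\Delta u=-|u|^2u,\qquad u|_{t=0}=E_0 .
\end{equation}
This is a two-dimensional cubic Schr\"odinger equation on each characteristic $z-t=\mathrm{const}$. It underlies the classical theory of self-focusing, in which the decisive quantity is the power $\int|E|^2dx$.

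The system \eqref{eq:dZ} is locally well-posed. Its conserved energy, however, contains the indefinite term $\Im\int\overline E\partial_zE$ and gives no control of solutions. In this paper we construct global solutions and determine, up to a borderline case, when \eqref{eq:NLS} is a stable approximation of \eqref{eq:dZ}. The answer is not given by the power.

With $N=n-i(\alpha|D|)^{-1}\partial_tn$, the system becomes
\begin{equation}\label{eq:fo}
i(\partial_t+\partial_z)E+\Delta E=\Re(N)E,\qquad i\partial_tN+\alpha|D|N=-\alpha|D||E|^2 .
\end{equation}
By a solution we mean a pair in $C([0,T];H^\infty(\R^3))$. If $T=\infty$, we read $[0,T]$ as $[0,\infty)$.

Let $q\in\cS(\R)$. We call $\mu\in\C$ with $\Re\mu\ge0$ an \emph{exponent} of $q$ if
\begin{equation}\label{eq:ZS}
W(r)=\frac12\int_{-\infty}^r qB\,dr',\qquad B(r)=\frac12\int_r^\infty e^{\mu(r-r')}\,\overline qW\,dr'
\end{equation}
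has a non-zero bounded solution. In differential form, $W'=\frac12qB$ and $B'=\mu B-\frac12\overline qW$. This is the Zakharov--Shabat system \cite{ZS72} with potential $q/2$. Exponents with $\Re\mu>0$ correspond to its eigenvalues, and imaginary exponents to its spectral singularities.

A profile $f\in\cS(\R^2)$ is called \emph{stable} if none of its restrictions $r\mapsto f(x_0+re)$, $|e|=1$, has an exponent. It is called \emph{unstable} if some restriction has an exponent with $\Re\mu>0$.

Fix an integer $k\ge5$ and let $s=k+\frac12$. Unless a domain is indicated, Sobolev norms refer to the transverse variable, and $\|f\|_{\Sigma^j}=\sum_{|\beta|+|\beta'|\le j}\|x^\beta\partial^{\beta'}f\|_{L^2}$. In the following theorems, $E_0,N_0\in\cS(\R^3)$ are supported in a slab $\R^2\times J$, where $J$ is a compact interval, and $u$ solves \eqref{eq:NLS}.

\begin{thm}\label{thm:main}
Let $0<T\le\infty$ and suppose that $u$ exists on $[0,T]$. If $T=\infty$, suppose also that $u(t,x,z+t)\in L^4_{t,x}$ for every $z$. Assume that $u(t,\cdot,z)$ is stable for all $t\in[0,T]$ and $z\in\R$.

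Then there are $\alpha_0,\eps_0,C>0$ with the following property. Let $\alpha\ge\alpha_0$, and let $\widetilde E_0,\widetilde N_0\in\cS(\R^3)$ be supported in $\R^2\times J$ and satisfy
\[
\eps:=\alpha^{\frac12}\|\widetilde E_0-E_0\|_{L^\infty_z\Sigma^{k+1}}+\|\widetilde N_0-N_0\|_{L^2_zH^k}\le\eps_0 .
\]
Then \eqref{eq:fo} has a unique solution on $[0,T]$ with data $(\widetilde E_0,\widetilde N_0)$, and for all $t\in[0,T]$
\begin{equation}\label{eq:conv}
\|E(t)-u(t)\|_{L^\infty_zH^s}\le C\big(\eps+\alpha^{-\frac12}\log(2\alpha)\big),\qquad \|E(t)\|_{L^\infty}\le\frac{C}{1+t}.
\end{equation}
If $T=\infty$, the solution scatters: the pair $\big(e^{-t(i\Delta-\partial_z)}E(t),e^{-i\alpha t|D|}N(t)\big)$ converges in $L^2_zH^s\times L^2_zH^k$ as $t\to\infty$. If $E_0=0$, one may take $\alpha_0=1$.
\end{thm}

The spectral hypothesis is necessary, apart from the case of imaginary exponents.

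\begin{thm}\label{thm:inst}
Suppose that $u$ exists on $[0,T]$, $T<\infty$, and that $u(t_0,\cdot,z_0)$ is unstable for some $t_0\in[0,T)$ and $z_0\in\R$. Then there is $\theta>0$ with the following property. For every large $\alpha$ there is $\widetilde N_0\in\cS(\R^3)$, supported in a slab independent of $\alpha$, such that
\[
\|\widetilde N_0-N_0\|_{L^2_zH^k}\le e^{-\theta\alpha},
\]
and the solution of \eqref{eq:fo} with data $(E_0,\widetilde N_0)$ either does not exist on $[0,T]$ or satisfies $\sup_{t\le T}\|E(t)-u(t)\|_{L^\infty_zH^s}\ge\theta$.
\end{thm}

The hypotheses can be checked in terms of
$\Theta(f)=\sup_{x_0,\,|e|=1}\int_\R|f(x_0+re)|\,dr$.

\begin{thm}\label{thm:crit}
\begin{enumerate}
\item[(a)] If $\Theta(f)<\pi$, then $f$ is stable. If $f\ge0$ and $\Theta(f)>\pi$, then $f$ is unstable.
\item[(b)] If $\Theta(u(t,\cdot,z))<\pi$ for all $z$ as long as $u$ exists, then $u$ is global and Theorem \ref{thm:main} applies with $T=\infty$.
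\item[(c)] Every non-zero $f\ge0$ with $\|\nabla f\|_{L^2}^2\le\frac12\|f\|_{L^4}^4$ is unstable.
\item[(d)] For every $E_0$ and all sufficiently large $b>0$, Theorem \ref{thm:main} applies with $T=\infty$ to $e^{ib|x|^2}E_0$.
\end{enumerate}
\end{thm}

Thus, for $E_0\ge0$, the subsonic limit is stable on some time interval if $\sup_z\Theta(E_0(\cdot,z))<\pi$, and it is unstable on every time interval if this quantity exceeds $\pi$. A Gaussian beam crosses this threshold at the power $\pi^2/2\approx4.93$. This is well below the critical power for self-focusing, which is the mass $\approx11.7$ of the ground state. By (c), the ground state and all non-negative beams of negative energy are unstable. On the other hand, (d) provides global solutions of arbitrarily large power.

If $(E,n)$ solves \eqref{eq:dZ}, then $(\alpha^{-1}E,\alpha^{-2}n)(\alpha^{-2}t,\alpha^{-1}x,\alpha^{-2}z)$ solves the same system with $\alpha=1$. For that normalisation, Theorem \ref{thm:main} therefore covers small pulses with arbitrary $N_0$ as well as wide pulses of any size. The $L^4$ assumption on $u$ is automatic below the critical power, by \cite{W83} and the transformation \eqref{eq:lens}. We do not decide the case in which only imaginary exponents occur. Theorem \ref{thm:inst} is an instability in the norms of Theorem \ref{thm:main}. The perturbations used there are not small in stronger norms, and blow-up is not asserted.

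\subsection*{Previous results}
The question of well-posedness for \eqref{eq:dZ} was raised in \cite{CC04}. Local well-posedness was proved by Linares, Ponce and Saut \cite{LPS05}. The regularity was lowered by Barros and Linares \cite{BL15}, by Kato \cite{K21}, and by Herr, Kato, Kinoshita and Spitz \cite{HKKS}, whose paper is our starting point. Like these works, we combine local smoothing with a maximal function bound, but we do not try to minimise the regularity. The global problem is stated as open in \cite{BL15,K21}, and we are not aware of an earlier global existence theorem.

Colin and M\'etivier \cite{CM06} showed that the periodic problem is ill-posed because of a resonance between the two equations. They observed that a localised beam amplifies the resonant waves only by a bounded factor. Our results show when this bound is uniform in $\alpha$. For the classical Zakharov system, the subsonic limit holds without any spectral condition, see \cite{SW86,KPV95,MN08} and the recent paper \cite{JSW26}.

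Several ingredients have predecessors. In plasma physics, the mechanism behind Theorem \ref{thm:inst} is known as the absolute instability of counter-propagating waves in a slab \cite{K65,PLP73}. The stabilising effect of a varying phase mismatch, which is behind Lemma \ref{lem:infty}, was found in \cite{R72}. See \cite{LR04} for Brillouin instabilities in the present model. The sharp $L^1$ threshold for Zakharov--Shabat eigenvalues is due to Klaus and Shaw \cite{KS03}. High-frequency resolvents were compared with Volterra operators along rays in \cite{GSW20}. Instability proofs by geometric optics are familiar from fluid mechanics \cite{FV91}, and the data in (d) are those of \cite{CW92}.

\subsection*{Organisation of the paper}
Section \ref{sec:pre} contains notation and linear estimates. In Section \ref{sec:gwp} we deduce Theorem \ref{thm:main} from an estimate for the linearised system that is uniform in $\alpha$. This estimate is the core of the paper and is established in Section \ref{sec:lin}. Theorem \ref{thm:inst} is proved in Section \ref{sec:inst}, and Theorem \ref{thm:crit} in an appendix.

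\section{Preliminaries}\label{sec:pre}

\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$ for a constant $C$. Let $\LR x=(1+|x|^2)^{1/2}$, $\|f\|_{H^r_a}=\|\LR x^a\LR D^rf\|_{L^2}$ and $L^2_a=H^0_a$. For all $a,a'$, multiplication by a Schwartz function maps $H^r_a$ to $H^r_{a'}$, and its commutator with $\LR D^k$ maps $H^{r+k-1}_a$ to $H^r_{a'}$.

In this section any integer $k\ge4$ is allowed, and $s=k+\frac12$. Let $Q$ range over the unit squares of the lattice $\mathbb Z^2$. For a time interval $I$ we set
\begin{align*}
\|w\|_{X(I)}&=\|w\|_{L^\infty(I;H^s)}+\sup_Q\|w\|_{L^2(I;H^{k+1}(Q))}+\Big(\sum_Q\|w\|^2_{L^\infty(I\times Q)}\Big)^{\frac12},\\
\|F\|_{Y(I)}&=\sum_{|\beta|\le k}\ \inf_{\partial^\beta F=F_1+F_2}\Big(\|F_1\|_{L^1(I;H^{1/2})}+\sum_Q\|F_2\|_{L^2(I\times Q)}\Big),
\end{align*}
and $P(I)=L^2(I;H^k)+L^1(I;W^{k+1,\infty})$. Since $\LR x^{-2}$ is square summable over the lattice,
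\begin{equation}\label{eq:weights}
\|w\|_{L^2H^{k+1}_{-2}}\lesssim\|w\|_X,\qquad \|F\|_Y\lesssim\min\big(\|F\|_{L^2H^k_2},\|F\|_{L^1H^s}\big).
\end{equation}

\subsection*{Linear estimates}
We use the smoothing estimates of Kenig, Ponce and Vega \cite[Theorems 2.1 and 2.3]{KPV93}, namely
\begin{align*}
\sup_Q\||D|^{\frac12}e^{it\Delta}f\|_{L^2(\R\times Q)}&\lesssim\|f\|_{L^2},\\
\sup_Q\Big\|\nabla\int_0^te^{i(t-t')\Delta}F\,dt'\Big\|_{L^2(\R\times Q)}&\lesssim\sum_Q\|F\|_{L^2(\R\times Q)}.
\end{align*}

\begin{lem}\label{lem:schr}
Let $I$ be an interval of length at most $1$, and $t_0\in\overline I$.
\begin{enumerate}
\item[(a)] If $(i\partial_t+\Delta)w=F$, then $\|w\|_X\lesssim\|w(t_0)\|_{H^s}+\|F\|_Y$.
\item[(b)] $\|nw\|_Y\lesssim\|n\|_P\|w\|_X$ and $\|w_1\overline{w_2}\|_{L^2H^{k+1}}\lesssim\|w_1\|_X\|w_2\|_X$.
\item[(c)] Let $I_j=[t_j,t_{j+1}]$, $j\ge0$, have length at most $1$, and let $\sum_j\|n\|_{P(I_j)}\le\Lambda$. For given $w(t_0)$, the equation $(i\partial_t+\Delta)w=nw+F$ has a solution, unique in $C_tL^2$, and
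\[
\sup_j\|w\|_{X(I_j)}\le C(\Lambda)\Big(\|w(t_0)\|_{H^s}+\sum_j\|F\|_{Y(I_j)}\Big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Apply the two smoothing estimates, the dual of the first one, and Minkowski's inequality to $\partial^\beta w$, $|\beta|\le k$. This bounds the first two parts of the $X$ norm. For the third part, sum the inequality
\[
\|w\|_{L^\infty(I\times Q)}\lesssim\|w(t_0)\|_{H^2(Q)}+\int_I\|\partial_tw\|_{H^2(Q)}\,dt
\]
in $\ell^2_Q$. The result is at most $C(\|w\|_{L^\infty H^4}+\|F\|_{L^1H^2})$, and $\|F\|_{L^1H^2}\lesssim\|F\|_Y$.

(b) Recall that $H^a\cdot H^b\subset H^r$ if $a,b\ge r\ge0$ and $a+b>r+1$. If $n\in L^1W^{k+1,\infty}$, then $nw\in L^1H^s$. Let $n\in L^2H^k$ and $|\beta|\le k$. The Cauchy--Schwarz inequality gives $\sum_Q\|w\partial^\beta n\|_{L^2(I\times Q)}\le\|w\|_X\|n\|_{L^2H^k}$. The other terms of $\partial^\beta(nw)$ lie in $L^1H^{1/2}$ by the product rule. In a derivative of $w_1\overline{w_2}$, a term with $k+1$ derivatives on one factor is estimated by the second and third parts of the $X$ norm. The other terms lie in $L^\infty L^2$ by the product rule.

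(c) Divide $I_j$ into at most $C(\Lambda)$ intervals on which $\|n\|_P$ is small. By (a) and (b), there is a solution with $\|w\|_{X(I_j)}\le C(\Lambda)(\|w(t_j)\|_{H^s}+\|F\|_{Y(I_j)})$. It is unique because $n\in L^1L^\infty$. Duhamel's formula then gives
\[
\|w(t_{j+1})\|_{H^s}\le\big(1+C(\Lambda)\|n\|_{P(I_j)}\big)\|w(t_j)\|_{H^s}+C(\Lambda)\|F\|_{Y(I_j)},
\]
which we iterate.
\end{proof}

For $\omega\in\C\setminus[0,\infty)$ let $G(\omega)=(|D|^2-\omega)^{-1}$.

\begin{lem}\label{lem:wave}
\begin{enumerate}
\item[(a)] The operators $|D|^2G(\omega):H^1_1\to L^2_{-1}$ are uniformly bounded. So are $G(\omega):L^2_1\to H^1_{-1}$ for $|\Im\omega|\ge1$.
\item[(b)] $\|e^{it|D|}f\|_{L^2(\R;L^2_{-1})}\lesssim\|f\|_{L^2}$.
\item[(c)] $|e^{it|D|}f(x)|\lesssim\LR x^2\LR t^{-2}$, uniformly for $f$ in a bounded subset of $\cS(\R^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
After a Fourier transform in $x_2$, the operator $D_1G(\omega)$ is the convolution with $\frac i2\operatorname{sgn}(x_1)e^{i\nu|x_1|}$, where $\nu^2=\omega-\xi_2^2$ and $\Im\nu>0$. It therefore maps $L^1_{x_1}L^2_{x_2}$ to $L^\infty_{x_1}L^2_{x_2}$ with norm at most $\frac12$. By symmetry, $\nabla G(\omega):L^2_1\to L^2_{-1}$ is uniformly bounded, and (a) follows.

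By Plancherel's theorem in $t$, the dual of (b) follows from the trace inequality $\int_{|\xi|=r}|\widehat g|^2\lesssim\|\widehat g\|_{H^1}^2$. This holds uniformly in $r$, since a circle consists of four graphs of slope at most one. For (c), write the Fourier integral in polar coordinates and integrate by parts twice in $|\xi|$. The first boundary term vanishes.
\end{proof}

\subsection*{The system for fixed sound speed}
For a function of $(t,x,z)$ we write $E^\sigma(t,x)=E(t,x,t-\sigma)$ and call this a \emph{slice}. For $T<\infty$ define
\[
\|(E,N)\|_{Z^k}=\big\|\|E^\sigma\|_{X([0,T])}\big\|_{L^2_\sigma}+\sup_\sigma\|N^\sigma\|_{L^2([0,T];H^k)}+\|N\|_{L^\infty_tL^2_zH^k}.
\]
Let $(i\partial_t+\alpha|D|)M=-\alpha|D|g$. In Duhamel's formula at fixed $z$, use $\sigma'=t'-z$ as the variable of integration. Minkowski's inequality then gives
\begin{equation}\label{eq:mink}
\|M^\sigma\|_{L^2H^k}\le\|M(0)\|_{L^2_zH^k}+\alpha\int_{-\infty}^\sigma\|g^{\sigma'}\|_{L^2H^{k+1}}\,d\sigma' .
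\end{equation}
The same bound, with the integral taken over $\R$, holds for $\|M\|_{L^\infty_tL^2_zH^k}$.

\begin{lem}\label{lem:fixed}
Fix $\alpha$ and $T<\infty$. Let $(E,N)\in Z^k$ satisfy the integral form of \eqref{eq:fo} with data in $H^\infty(\R^3)$. Then $(E,N)\in C([0,T];H^\infty(\R^3))$. Conversely, every solution in this class belongs to $Z^k$ and is determined by its data. All data in $H^\infty(\R^3)$ that are sufficiently close to $(E,N)(0)$ in $L^2_zH^s\times L^2_zH^k$ generate solutions on $[0,T]$. Their distance to $(E,N)$ in $Z^k$ is at most a constant times the distance of the data.
\end{lem}

\begin{proof}
Given $(E_1,N_1),(E_2,N_2)\in Z^k$, consider the linear system
\begin{equation}\label{eq:diff}
\begin{split}
(i\partial_t+i\partial_z+\Delta)w&=\Re(N_1)w+\Re(M)E_2+F,\\
(i\partial_t+\alpha|D|)M&=-\alpha|D|(\overline{E_1}w+E_2\overline w+g).
\end{split}
\end{equation}
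By Lemma \ref{lem:schr},
\[
\|w^\sigma\|_X\lesssim\|w^\sigma(0)\|_{H^s}+\|F^\sigma\|_Y+\|E_2^\sigma\|_X\|M^\sigma\|_{L^2H^k}.
\]
Inserting this in \eqref{eq:mink} gives a Volterra inequality for $\|M^\sigma\|_{L^2H^k}$ with the integrable coefficient $\|E_1^\sigma\|_X^2+\|E_2^\sigma\|_X^2$. By iteration and Gronwall's lemma, \eqref{eq:diff} has a unique solution in $Z^k$, and
\[
\|(w,M)\|_{Z^k}\lesssim\|w(0)\|_{L^2_zH^s}+\|M(0)\|_{L^2_zH^k}+\|F^\sigma\|_{L^2_\sigma Y}+\|g^\sigma\|_{L^1_\sigma L^2H^{k+1}}.
\]
The difference of two solutions satisfies \eqref{eq:diff} with $F=g=0$, which proves uniqueness in $Z^k$. Nearby solutions are obtained by contraction, with $(E_j,N_j)=(E,N)$, $F=w\Re M$ and $g=|w|^2$.

For the smoothness we use the invariance under translations in $(x,z)$. Suppose that all $(x,z)$-derivatives of $(E,N)$ of order at most $j$ lie in $Z^k$. A difference quotient of a derivative of order $j$ solves \eqref{eq:diff}, where $(E_1,N_1)$ is a translate of $(E,N)$ and $E_2=E$. The terms $F$ and $g$ are sums of products of functions that are bounded in $Z^k$. Hence the derivatives of order $j+1$ lie in $Z^k$. Continuity in time follows from the equations. Finally, smooth solutions lie in $Z^k$ by Lemma \ref{lem:schr}(a) and \eqref{eq:mink}.
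\end{proof}

\section{Global solutions of the degenerate Zakharov system}\label{sec:gwp}

In this section and the next, we assume the hypotheses of Theorem \ref{thm:main}. Constants may depend on $E_0,N_0,J,T,k$, but not on $\alpha$.

After a translation, $J=[1,L]$. Only the slices with $\sigma=t-z\in[-L,-1]$ carry light. We compactify them by the pseudo-conformal transformation
\begin{equation}\label{eq:lens}
\zeta=1-\frac1z,\quad y=\frac xz,\quad E=\frac1ze^{\frac{i|x|^2}{4z}}E^\sharp(\sigma,\zeta,y),\quad N=\frac1{z^2}N^\sharp(\sigma,\zeta,y).
\end{equation}
It turns \eqref{eq:fo} into
\begin{equation}\label{eq:sharp}
(i\partial_\zeta+\Delta)E^\sharp=\Re(N^\sharp)E^\sharp,\qquad (i\partial_\sigma+c|D|)N^\sharp=-c|D||E^\sharp|^2,
\end{equation}
with $c=\alpha/z=\alpha(1-\zeta)$. This system is posed on the bounded set
\[
\Omega=\{(\sigma,\zeta)\in[-L,-1]\times[0,1):0\le\sigma+z\le T\}.
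\]
The sections of $\Omega$ at fixed $\sigma$ or fixed $\zeta$ are intervals, and all norms are taken over these sections. The Schr\"odinger equation starts at $z=-\sigma$. The wave equation starts at $\sigma_0(\zeta)=\max(-L,-z)$, with zero data if $z>L$.

Let $U=u^\sharp$, defined as for $E$. It solves $(i\partial_\zeta+\Delta)U=-|U|^2U$, and the $L^4$ norm of each slice is preserved by \eqref{eq:lens}. The cubic equation on $\R^2$ propagates the Schwartz class, its solutions depend smoothly on the data, and they can be continued while the space-time $L^4$ norm is finite, see \cite{C03}. Hence $U$ extends to a smooth $\cS(\R^2)$-valued function on a neighbourhood of the compact set $\overline\Omega$.

\begin{prop}\label{prop:lin}
Let $V$ be real with $\|V\|_{L^\infty(\Omega;H^{k+1})}\le\Lambda$, let $g$ be real, and let $\alpha\ge1$. Consider
\begin{equation}\label{eq:linsys}
(i\partial_\zeta+\Delta-V)w=U\Re M+F,\quad (i\partial_\sigma+c|D|)M=-c|D|\big(2\Re(\overline Uw)+g\big)
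\end{equation}
on $\Omega$, with data $w_0(\sigma)$ and $M_0(\zeta)$, where $M_0=0$ for $z>L$. There is a solution, depending linearly on $(w_0,M_0,F,g)$, such that
\begin{multline}\label{eq:linest}
\|(w,M)\|_\alpha:=\alpha^{\frac12}\|w\|_{L^2_\sigma X}+\|M\|_{L^\infty_\sigma L^2_\zeta H^k}\\
\le C(\Lambda)\big(\alpha^{\frac12}\|w_0\|_{L^2_\sigma H^s}+\|M_0\|_{L^2_\zeta H^k}+\alpha^{\frac12}\|F\|_{L^2_\sigma Y}+\alpha\|g\|_{L^1_\sigma L^2_\zeta H^{k+1}}\big).
\end{multline}
\end{prop}

We prove this in Section \ref{sec:lin} and now derive the main theorem from it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: an approximate solution.}
Let $N^a$ solve the wave equation in \eqref{eq:sharp} with source $|U|^2$ and data $N_0^\sharp$. Put $\Xi=N^a+|U|^2$. Then
\[
\Xi(\sigma)=e^{ic(\sigma-\sigma_0)|D|}\Xi(\sigma_0)+\int_{\sigma_0}^\sigma e^{ic(\sigma-\sigma')|D|}\partial_\sigma|U|^2(\sigma')\,d\sigma'.
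\]
The functions $\Xi(\sigma_0)$ and $\partial_\sigma|U|^2$ range in a bounded subset of $\cS$. Thus $V=\Re N^a$ is bounded in $L^\infty(\Omega;H^{k+1})$. Moreover, $\Xi(\sigma_0)=0$ for $z>L$, and $c(\sigma-\sigma_0)\ge\alpha t/L$ for $z\le L$. By Lemma \ref{lem:wave}(c),
\[
|\partial^\beta\Xi|\lesssim\LR y^2\big(\LR{\alpha t}^{-2}+\min(1,c^{-1})\big),\qquad|\beta|\le k+1.
\]
On a slice we have $d\zeta=z^{-2}dt$ and $c=\alpha(1-\zeta)$, so that
\begin{equation}\label{eq:err}
\sup_\sigma\|U\Re\Xi\|_{L^1_\zeta\Sigma^{k+1}}\lesssim\alpha^{-1}\log(2\alpha).
\end{equation}

\emph{Step 2: the fixed point.}
The pair $(E^\sharp,N^\sharp)=(U+w,N^a+M)$ solves \eqref{eq:sharp} if and only if $(w,M)$ solves \eqref{eq:linsys} with
\[
F=U\Re\Xi+w\Re M,\qquad g=|w|^2 .
\]
The data satisfy $\alpha^{1/2}\|w_0\|_{L^\infty_\sigma H^s}+\|M_0\|_{L^2_\zeta H^k}\lesssim\eps$. By Lemma \ref{lem:schr}(b),
\[
\alpha^{\frac12}\|w_1\Re M_2\|_{L^2_\sigma Y}+\alpha\|w_1\overline{w_2}\|_{L^1_\sigma L^2_\zeta H^{k+1}}\lesssim\|(w_1,M_1)\|_\alpha\|(w_2,M_2)\|_\alpha .
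\]
Suppose that $\eps_1:=\eps+\alpha^{-1/2}\log(2\alpha)$ is small. Then Proposition \ref{prop:lin}, \eqref{eq:err} and the contraction principle give a solution with $\|(w,M)\|_\alpha\lesssim\eps_1$. If $E_0=0$, the left-hand side of \eqref{eq:err} vanishes, and it suffices that $\eps$ is small.

\emph{Step 3: return to the original variables.}
Let $I_j=[j,j+1]\cap[0,T]$. If $m=z^{-2}m^\sharp$, then
\begin{equation}\label{eq:Psum}
\sum_j\|m^\sigma\|_{P(I_j)}\lesssim\|m^\sharp(\sigma)\|_{L^2_\zeta H^k}.
\end{equation}
To see this, split $m$ smoothly at frequency one. The low-frequency part has $W^{k+1,\infty}$ norm at most $Cz^{-2}\|m^\sharp\|_{H^2}$, and $dt=z^2d\zeta$. The high-frequency part has $H^k$ norm at most $Cz^{-1-k}\|m^\sharp\|_{H^k}$. Since $z\ge1+t$, its norm in $L^2(I_j;H^k)$ is at most $C(1+j)^{-k}\|m^\sharp\|_{L^2_\zeta H^k}$.

Define $E$ by \eqref{eq:lens}, extended by zero to the other slices, and define $N$ everywhere by Duhamel's formula. By \eqref{eq:Psum} and Lemma \ref{lem:schr}(c), the slices $E^\sigma$ and $u^\sigma$ are bounded in $X(I_j)$, uniformly in $j$ and $\sigma$. So $(E,N)\in Z^k$ on bounded time intervals. By Lemma \ref{lem:fixed} it is a smooth solution and it is unique.

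The difference to $u$ satisfies
\[
(i\partial_t+i\partial_z+\Delta)(E-u)=\Re(N)(E-u)+z^{-2}\Re(M)u+z^{-2}\Re(\Xi)u .
\]
By \eqref{eq:Psum} and Lemma \ref{lem:schr}(b), the second term on the right is $O(\eps_1)$ in $\ell^1_jY(I_j)$ on every slice. Under \eqref{eq:lens}, $\nabla_x$ becomes $\frac i2y+z^{-1}\nabla_y$. Hence the $L^1_tH^{k+1}$ norm of the third term is bounded by \eqref{eq:err}. Lemma \ref{lem:schr}(c) gives the first estimate in \eqref{eq:conv}. Applied to \eqref{eq:sharp}, the same lemma gives $\sup_\sigma\|E^\sharp\|_X\lesssim1$, which implies the second estimate.

Let $T=\infty$. Since $\sum_j\|(\Re(N)E)^\sigma\|_{Y(I_j)}\lesssim1$, the functions $e^{-it\Delta}E^\sigma(t)$ are uniformly bounded and converge in $H^s$. Dominated convergence in $\sigma$ yields scattering of $E$. As in \eqref{eq:mink}, the increment of $e^{-i\alpha t|D|}N(t)$ after time $t'$ is bounded in $L^2_zH^k$ by
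\[
\alpha\int_{-L}^{-1}\||E^\sigma|^2\|_{L^2([t',\infty);H^{k+1})}\,d\sigma .
\]
This tends to zero, because $\||E^\sigma|^2\|_{L^2_tH^{k+1}}\lesssim\||E^\sharp(\sigma)|^2\|_{L^2_\zeta H^{k+1}}\lesssim1$.
\end{proof}

\section{Estimates for the linearised system}\label{sec:lin}

Functions on $\Omega$ are extended by zero. Let $S$ and $S_V$ be the retarded inverses of $i\partial_\zeta+\Delta$ and $i\partial_\zeta+\Delta-V$. For real $m$ and $g$ put
\[
\cT m=2\Re\big(\overline US_V(Um)\big),\qquad
\cR g=-c|D|\int_{-\infty}^\sigma\sin\big(c(\sigma-\sigma')|D|\big)g(\sigma')\,d\sigma',
\]
and $\cK=\cR\cT$. Let $\cH=L^2(\Omega;H^k_{-2})$ and $\cH'=L^2(\Omega;H^{k+1}_2)$. By \eqref{eq:weights} and Lemma \ref{lem:schr}, the operator $\cT:\cH\to\cH'$ is bounded. The Laplace transform in $\sigma$, with variable $p'$, $\Re p'>0$, turns $\cR$ into
\begin{equation}\label{eq:Rsymb}
-|D|^2G(\omega'),\qquad\omega'=-(p'/c)^2\notin[0,\infty).
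\end{equation}
By Lemma \ref{lem:wave}(a) and Plancherel's theorem, letting $\Re p'\to0$, the operator $\cR:\cH'\to\cH$ is bounded uniformly in $\alpha$. The operator $\cK$ is not small, and our task is to show that
\begin{equation}\label{eq:inverse}
\|(1-\cK)^{-1}\|_{\cH\to\cH}\le C(\Lambda)\qquad\text{for all }\alpha\ge1 .
\end{equation}
We first treat two model problems with frozen coefficients. For $f\in\cS(\R^2)$ let $\cT_0m=2\Re(\overline fS(fm))$, extended complex linearly.

\subsection*{Constant sound speed}
Let $c$ be constant. The Laplace transform in the Schr\"odinger time, with variable $p$, turns $S$ into $-G(\omega)$, where $\omega=ip$. It turns the complex conjugate of $S$ into $-G(-\omega)$. Hence $\cR\cT_0$ has the operator-valued symbol
\[
K(\omega,\omega')=|D|^2G(\omega')\big(\overline fG(\omega)f+fG(-\omega)\overline f\big).
\]

\begin{lem}\label{lem:symbol}
If $f$ is stable, there are $\gamma,C\ge1$ such that $\|(1-K(\omega,\omega'))^{-1}\|\le C$ on $L^2_{-2}$ whenever $\Im\omega\ge\gamma$ and $\omega'\notin[0,\infty)$.
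\end{lem}

\begin{proof}
Since $K$ is compact, it suffices to bound $1-K$ from below. Complex conjugation replaces $(\omega,\omega')$ by $(-\overline\omega,\overline{\omega'})$, so we may assume $\Re\omega\ge0$. Then $\|G(-\omega)\|_{L^2\to H^1}\lesssim\gamma^{-1/2}$, and the second summand of $K$ has norm $O(\gamma^{-1/2})$. It remains to bound $1-A$ from below on $L^2$, uniformly for large $\gamma$, where
\[
A=h_1|D|^2G(\omega')h_2G(\omega)h_3,\qquad h_1=\LR x^{-2},\quad h_2=\overline f,\quad h_3=\LR x^2f .
\]
Let $\nu,\nu'$ be square roots of $\omega,\omega'$ with non-negative real part. Then $\Im\nu>0$ and $\Im\nu'\ne0$. For a unit vector $e$ let $D_e=e\cdot D$ and
\[
A_e=\tfrac14h_1(D_e-\nu')^{-1}h_2(D_e-\nu)^{-1}h_3 .
\]
The operator $(D_e-\nu)^{-1}$ acts on each line of direction $e$. Its kernel is $ie^{i\nu(r-r')}1_{r>r'}$ if $\Im\nu>0$, and $-ie^{i\nu(r-r')}1_{r<r'}$ if $\Im\nu<0$. Together with Lemma \ref{lem:wave}(a), this shows that for arbitrary $h_j$
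\begin{equation}\label{eq:tri}
\|A\|+\|A_e\|\lesssim\|\LR xh_1\|_{L^\infty}\|\LR x^2h_2\|_{W^{1,\infty}}\|\LR xh_3\|_{L^\infty}.
\end{equation}

\emph{Step 1: there is $c_0\in(0,1]$ such that $\|(1-A_e)g\|\ge c_0\|g\|$ for all $e,\nu,\nu'$.}
It suffices to prove this on each line, uniformly. Let $q$ and $h$ be the restrictions of $f$ and $h_1$ to the line. There $A_e$ has a kernel $h(r)\kappa(r,r'')q(r'')/h(r'')$ with $|\kappa|\le\frac14\|q\|_{L^1}$.

If $\Im\nu'>0$, then $\kappa$ is supported in $r''<r$. Hence $\|A_e^j\|\le C^j/(j-1)!$, and the Neumann series converges uniformly.

If $\Im\nu'<0$, let $\mu=i(\nu'-\nu)$. Then $\kappa=e^{i\nu(r-r'')}\kappa_\mu$, where
\begin{equation}\label{eq:kappa}
\kappa_\mu(r,r'')=\frac14\int_{\max(r,r'')}^\infty e^{\mu(r-r')}\,\overline q(r')\,dr' .
\end{equation}
This defines Hilbert--Schmidt operators which depend continuously on the line and on $(\nu,\nu')$ in the closed set $\Im\nu\ge0\ge\Im\nu'$. On this set $\Re\mu\ge0$. The non-zero spectrum of a Hilbert--Schmidt operator is determined by the traces of its powers of order $j\ge2$. In these traces the factors $e^{i\nu(r-r'')}$ cancel. So $1$ is an eigenvalue if and only if it is one for the kernel with $\kappa$ replaced by $\kappa_\mu$. Writing the eigenfunction as $hB$, this means that
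\begin{equation}\label{eq:BS}
B(r)=\int\kappa_\mu(r,r'')q(r'')B(r'')\,dr''
\end{equation}
has a non-zero bounded solution. This equation is equivalent to \eqref{eq:ZS}, so it has no such solution when $f$ is stable.

The norm of the operator tends to zero as the line tends to infinity. It also tends to zero as $|\mu|\to\infty$, since an integration by parts gives $|\kappa|\lesssim|\mu|^{-1}$. Adding the same real number to $\nu$ and $\nu'$ is a unitary conjugation. The remaining parameters form a compact set, so the inverses are uniformly bounded.

\emph{Step 2: high frequencies.}
Fix $\rho\ge1$, and let $\Pi_\eta$ be the projection onto the frequencies $|\xi-\eta|\le\rho$. We claim that
\begin{equation}\label{eq:HF}
\|(A-A_e)\Pi_{\lambda e}\|\to0\qquad\text{as }\lambda\to\infty,
\end{equation}
uniformly in $e$, in $\Im\omega\ge1$ and in $\omega'$.

By \eqref{eq:tri} and density we may assume $\widehat h_j\in C_c^\infty$. Then all frequencies that occur lie within a fixed distance of $\lambda e$. We may therefore multiply each resolvent by $\chi(D-\lambda e)$, for a fixed $\chi\in C_c^\infty$. The multipliers $\lambda G(\omega)$ and $\lambda^{-1}|D|^2G(\omega')$ have symbols
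\[
\frac{b(\xi)}2\Big(\frac1{|\xi|-\widetilde\nu}+\frac1{|\xi|+\widetilde\nu}\Big),\qquad (b,\widetilde\nu)=\Big(\frac\lambda{|\xi|},\nu\Big)\ \text{ and }\ \Big(\frac{|\xi|}\lambda,\nu'\Big),
\]
respectively. On the support of the cutoff, $b-1$, $|\xi|-e\cdot\xi$ and the second fraction are all $O(\lambda^{-1})$. With $\pm$ the sign of $\Im\widetilde\nu$, the first fraction equals $\pm i\int_0^\infty e^{\mp i\tau(|\xi|-\widetilde\nu)}d\tau$, and $|e^{\pm i\tau\widetilde\nu}|\le1$. The convolution kernel of
\[
\chi(D-\lambda e)\big(b(D)e^{\mp i\tau|D|}-e^{\mp i\tau D_e}\big)
\]
is $O(\LR\tau/\lambda)$. By two integrations by parts in the direction $e$, it is also $O(\LR x^2\LR\tau^{-2})$. Its absolute value therefore has $\tau$-integral $O(\lambda^{-1/3}\LR x^2)$. So each localised multiplier differs from $\frac12\chi(D-\lambda e)(D_e-\widetilde\nu)^{-1}$ by $O(\lambda^{-1/3})$ as an operator from $L^2_4$ to $L^2_{-4}$. The latter operator is uniformly bounded between these spaces, and the $h_j$ are now Schwartz functions. This proves \eqref{eq:HF}.

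\emph{Step 3: localisation.}
Let $\psi$ be smooth, supported in the unit ball, with $\|\psi\|_{L^2}=1$. Put $\psi_\eta=\rho^{-1}\psi((D-\eta)/\rho)$. Then $\int\|\psi_\eta g\|^2d\eta=\|g\|^2$, and $\psi_\eta=\int\rho a(\rho v)e^{iv\cdot(D-\eta)}dv$ for a fixed $a\in\cS$. Conjugation by $e^{iv\cdot D}$ translates the $h_j$, so \eqref{eq:tri} gives $\|[e^{iv\cdot D},A]\|\lesssim\min(|v|,1)$. By Plancherel's theorem in $\eta$,
\[
\int\|[\psi_\eta,A]g\|^2d\eta=(2\pi)^2\int\rho^2|a(\rho v)|^2\|[e^{iv\cdot D},A]g\|^2dv\lesssim\rho^{-2}\|g\|^2 .
\]
Fix $\rho$ such that this is at most $(c_0/4)^2\|g\|^2$. Next, choose $\lambda_0$ such that the norm in \eqref{eq:HF} is at most $c_0/2$ for $\lambda\ge\lambda_0$. For $|\eta|\le\lambda_0$ we have
\[
\|A\Pi_\eta\|\lesssim\|G(\omega)h_3\Pi_\eta\|_{L^2\to H^1}\lesssim(\lambda_0+\rho)/\gamma,
\]
so $\|A\Pi_\eta\|\le\frac12$ for large $\gamma$. Together with Step 1, we obtain $\|(1-A)\psi_\eta g\|\ge\frac{c_0}2\|\psi_\eta g\|$ for every $\eta$. Taking the $L^2_\eta$ norm gives $\|(1-A)g\|\ge\frac{c_0}4\|g\|$.
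\end{proof}

\subsection*{Large times}
Near $\zeta=1$ no spectral condition is needed, because the variation of $c$ destroys the resonance.

\begin{lem}\label{lem:infty}
Let $f\in\cS(\R^2)$ and $c=\alpha(1-\zeta)$. For functions of $(\sigma,\zeta)\in\R\times[1-\delta,1)$, the norm of $\cR\cT_0\cR:L^2H^1_2\to L^2L^2_{-2}$ tends to zero as $\delta\to0$, uniformly in $\alpha$.
\end{lem}

\begin{proof}
The operator $\cT_0:L^2L^2_{-2}\to L^2H^1_2$ depends continuously on $f\in\cS$, so we may assume that $\widehat f$ has compact support. We take the Laplace transform in $\sigma$ and prove bounds that are uniform in $\Re p'>0$. By \eqref{eq:Rsymb}, $\cR$ becomes $-|D|^2G(\nu^2z^2)$, where $\nu^2=-(p'/\alpha)^2$ and $\Re\nu\ge0$.

Let $\Pi_\rho(\zeta)$ be the projection onto the frequencies with $\big||\xi|-z\Re\nu\big|\le\rho$. Outside this set the symbol of $\cR$ is bounded by $|\xi|/\rho$. Hence $\Pi_\rho\cR$ is uniformly bounded from $H^1_2$ to $L^2_{-2}$, and replacing both factors $\cR$ by $\Pi_\rho\cR=\cR\Pi_\rho$ causes an error $O(\rho^{-1})$. Take $\rho\ge1$ so large that $\widehat f$ is supported in $|\xi|\le\rho$. Then $S$ may be replaced by $\Pi_{2\rho}S\Pi_{2\rho}$, and likewise its conjugate.

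For fixed $\xi$, this is an integral operator with kernel bounded by $1$ on
\[
I_\xi=\{\zeta\in[1-\delta,1):\big||\xi|-z\Re\nu\big|\le2\rho\}.
\]
We claim that $\LR\xi|I_\xi|\lesssim\rho\delta$. This is clear for $|\xi|\le4\rho$. If $|\xi|>4\rho$ and $\zeta\in I_\xi$, then
\[
\frac{\Re\nu}{|\xi|+2\rho}\le1-\zeta\le\frac{\Re\nu}{|\xi|-2\rho}.
\]
The left-hand side is at most $\delta$, so $|I_\xi|\le4\rho\delta/(|\xi|-2\rho)$, which proves the claim. Thus $\|\Pi_{2\rho}S\Pi_{2\rho}\|_{L^2L^2\to L^2H^1}\lesssim\rho\delta$. The norm in question is therefore $O(\rho^{-1}+\rho\delta)$. Let first $\delta\to0$ and then $\rho\to\infty$.
\end{proof}

\subsection*{Proof of Proposition \ref{prop:lin}}
Order the $(\sigma,\zeta)$-plane componentwise. We call an operator \emph{causal} if it preserves the property of being supported in an upper set. The operators $\cR$, $\cT$ and $\cT_0$ are causal. For a rectangle $\Gamma$, write $\cK_\Gamma=1_{\Gamma\cap\Omega}\cK1_{\Gamma\cap\Omega}$, and similarly for other operators. The set $\Gamma\cap\Omega$ is the intersection of an upper set and a lower set. Hence this compression is multiplicative on causal operators.

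\emph{Step 1: small rectangles.}
We show that every point of $\overline\Omega$ has a neighbourhood such that $(1-\cK_\Gamma)^{-1}$ is bounded uniformly for all rectangles $\Gamma$ in it and all $\alpha$.

If $\zeta=1$ at the given point, we keep the present variables and let $f$ be the value of $U$ there. If $\zeta<1$, we return to the variables $(\sigma,z,x)$ and let $f$ be the value of $u$, which is stable. In this case the norm of $\cH$ changes to an equivalent one near the point, and $\cK$ keeps its form, with $\zeta,U,V,c$ replaced by $z,u,z^{-2}V,\alpha$.

Let the neighbourhood have diameter $\delta$. In both cases,
\begin{equation}\label{eq:freeze}
\|\LR D^k\cT_\Gamma-(\cT_0)_\Gamma\LR D^k\|_{L^2H^k_{-2}\to L^2H^1_2}\lesssim\delta .
\end{equation}
Indeed, the coefficient differs from $f$ by $O(\delta)$ in $\cS$. Further, $S_V-S=SVS_V$, and multiplication by $V$ maps $X$ to $L^1H^s$ with norm $O(\delta)$. Finally,
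\[
\LR D^k\overline fSf-\overline fSf\LR D^k=[\LR D^k,\overline f]Sf+\overline fS[\LR D^k,f].
\]
Each commutator gains one derivative, and $S$ has norm at most $\delta$ on $L^2H^r$ for every $r$. This proves \eqref{eq:freeze}. Since $\cR$ commutes with $\LR D^k$, it suffices to bound $(1-(\cR\cT_0)_\Gamma)^{-1}$ on $L^2L^2_{-2}$, uniformly in $\alpha$ and in small $\delta$.

If $\zeta=1$, Lemma \ref{lem:infty} gives $\|(\cR\cT_0)_\Gamma^2\|\le\frac12$ for small $\delta$, which suffices. If $\zeta<1$, Lemma \ref{lem:symbol} shows that the symbol of $1-\cR\cT_0$ has a bounded holomorphic inverse on $\{\Re p>\gamma\}\times\{\Re p'>0\}$. By the Paley--Wiener theorem, $1-\cR\cT_0$ has a causal inverse on $e^{(\gamma+1)z+\sigma}L^2(\R^2;L^2_{-2})$, with norm independent of $\alpha$. Its compression inverts $1-(\cR\cT_0)_\Gamma$. For $\delta\le1/\gamma$ the exponential weight varies only by a bounded factor on $\Gamma$, so the required bound follows.

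\emph{Step 2: proof of \eqref{eq:inverse}.}
By compactness, $\overline\Omega$ is covered by a finite grid of rectangles, independent of $\alpha$, to each of which Step 1 applies. By causality, $1-\cK$ is block triangular with respect to the lexicographic order of the grid. Its blocks and the inverses of its diagonal blocks are uniformly bounded. This proves \eqref{eq:inverse}.

\emph{Step 3: proof of \eqref{eq:linest}.}
Denote the bracket on the right of \eqref{eq:linest} by $\mathcal D$. Let $w_1$ solve $(i\partial_\zeta+\Delta-V)w_1=F$ with data $w_0$. Then $\|w_1\|_{L^2_\sigma X}\lesssim\alpha^{-1/2}\mathcal D$. For $m=\Re M$, the system \eqref{eq:linsys} is equivalent to $w=w_1+S_V(Um)$ and
\[
(1-\cK)m=\Re\big(e^{ic(\sigma-\sigma_0)|D|}M_0\big)+\cR\big(2\Re(\overline Uw_1)\big)+\cR g,
\]
with $M$ given by Duhamel's formula. Lemma \ref{lem:wave}(b) yields
\begin{equation}\label{eq:led}
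\|e^{ic\sigma|D|}h\|_{L^2_\sigma H^k_{-2}}\lesssim c^{-\frac12}\|h\|_{H^k}.
\end{equation}
Since $c\ge\alpha/L$ on the support of $M_0$, the first term on the right has $\cH$ norm $O(\alpha^{-1/2}\mathcal D)$. So does the second, by the boundedness of $\cR$. For the third, \eqref{eq:led}, Minkowski's inequality and $c\le\alpha$ give
\[
\|\cR g\|_\cH\lesssim\alpha^{\frac12}\|g\|_{L^1_\sigma L^2_\zeta H^{k+1}}\le\alpha^{-\frac12}\mathcal D .
\]
By \eqref{eq:inverse} there is a solution with $\|m\|_\cH+\|w\|_{L^2_\sigma X}\lesssim\alpha^{-1/2}\mathcal D$. Finally, Duhamel's formula and the dual of Lemma \ref{lem:wave}(b) give
\[
\|M\|_{L^\infty_\sigma L^2_\zeta H^k}\lesssim\|M_0\|_{L^2_\zeta H^k}+\alpha^{\frac12}\|\overline Uw\|_{\cH'}+\alpha\|g\|_{L^1_\sigma L^2_\zeta H^{k+1}}\lesssim\mathcal D .
\]
This completes the proof of Proposition \ref{prop:lin}. \qed

\section{Instability}\label{sec:inst}

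For $q\in L^2(\R)$ we define on $L^2(\R)$ the operator
\[
\cA_qB=B'+\frac14\overline q\int_{-\infty}^{x_1}qB .
\]
It is a Hilbert--Schmidt perturbation of $\partial_{x_1}$. If $q_\tau$ is a continuous path in $L^2$, then $\partial_\tau B=\cA_{q_\tau}B$ can be solved in both time directions, and
\begin{equation}\label{eq:mono}
\frac d{d\tau}\|B\|_{L^2}^2=\frac14\Big|\int_\R q_\tau B\,dx_1\Big|^2\ge0 .
\end{equation}

\begin{lem}\label{lem:growth}
Let $q\in\cS(\R)$ have an exponent with $\Re\mu>0$. There are $\eps,\gamma>0$ and $B_*\in L^2\setminus\{0\}$ with the following property. If $\|q_\tau-q\|_{L^2}\le\eps$ on $[0,\tau_1]$, then the solution with $B(0)=B_*$ satisfies $\|B(\tau_1)\|_{L^2}\ge\eps e^{\gamma\tau_1}\|B_*\|_{L^2}$.
\end{lem}

\begin{proof}
A non-zero solution of \eqref{eq:ZS} satisfies $B\in H^1$ and $\cA_qB=\mu B$. By Duhamel's formula, $e^{\cA_q}$ is a compact perturbation of a translation. Its spectrum outside the closed unit disc is therefore discrete. Choose $1<r_-<r_+<|e^\mu|$ such that the closed annulus with these radii contains no spectrum.

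The Riesz projections give an invariant splitting $B=B_++B_-$, with $B_+$ in a non-zero subspace. For a suitable equivalent norm,
\[
|e^{\cA_q}B_+|\ge r_+|B_+|,\qquad|e^{\cA_q}B_-|\le r_-|B_-| .
\]
The solution operator over a unit time interval differs from $e^{\cA_q}$ by $O(\eps)$. For small $\eps$ it thus preserves the cone $|B_-|\le|B_+|$, on which it multiplies $|B_+|$ by at least $r_-$. Choose $B_*$ in the cone, and use \eqref{eq:mono} for non-integer times.
\end{proof}

The next lemma identifies $\alpha\cA_E$ as the generator of the high-frequency dynamics.

\begin{lem}\label{lem:GO}
Fix $\alpha$, and let $(E,N)$ be a solution of \eqref{eq:fo} on $[0,t_1]$. Let $B_0\in C_c^\infty(\R^3)$ be supported in $|x_2|\le1$, and let $B\in C([0,t_1];L^2(\R^3))$ solve
\begin{equation}\label{eq:ray}
\partial_tB=\alpha\cA_{E(t,\cdot,x_2,z)}B,\qquad B(0)=B_0 .
\end{equation}
Put $\varphi=\lambda x_1-\lambda^2z+\alpha\lambda(t-z)$. For large $\lambda$, the solution $(E^\lambda,N^\lambda)$ with data $(E(0),N(0)+\lambda^{-k}e^{i\varphi(0)}B_0)$ exists on $[0,t_1]$, and
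\[
\liminf_{\lambda\to\infty}\|E^\lambda(t_1)-E(t_1)\|_{L^2_zH^s}^2\ge\frac{c_1}\alpha\big(\|B(t_1)\|_{L^2}^2-\|B_0\|_{L^2}^2\big).
\]
The constant $c_1>0$ depends only on $k$ and $t_1$.
\end{lem}

\begin{proof}
Let $\eps_\lambda=\lambda^{4-k}$, which tends to zero. By Lemma \ref{lem:fixed}, the solution exists for large $\lambda$, and $(w,M)=\eps_\lambda^{-1}(E^\lambda-E,N^\lambda-N)$ is bounded in $Z^4$. With $n=\Re N$ and $m=\Re M$,
\begin{align}
(i\partial_t+i\partial_z+\Delta)w&=F:=Em+nw+\eps_\lambda mw,\label{eq:w}\\
(i\partial_t+\alpha|D|)M&=-\alpha|D|\big(\overline Ew+E\overline w+\eps_\lambda|w|^2\big).\label{eq:M}
\end{align}
We have the following uniform bounds: $M$ in $L^2_{t,z}H^4$, $w$ in $L^2_{t,z}(H^{9/2}\cap H^5_{-2})$, $mw$ in $L^1_{t,z}W^{4,1}$, and $|w|^2$ in $L^1_{t,z}H^5$.

For $r\ge0$ one has $\|ge^{\pm i\lambda x_1}\|_{H^{-r}}\lesssim\lambda^{-r}\|g\|_{H^r}$, and similarly with weights. We pass to a subsequence that realises the lower limit and along which
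\[
\lambda^4e^{\mp i\varphi}M\rightharpoonup B_\pm\ \text{ in }L^2_{t,z}H^{-4},\qquad
\lambda^5e^{\mp i\varphi}w\rightharpoonup W_\pm\ \text{ in }L^2_{t,z}H^{-5}_{-2}.
\]
Integration by parts shows that $B_+$ is also the weak limit of $e^{-i\varphi}D_1^4M$, so $B_+\in L^2$. Below, $\psi$ denotes a smooth test function with compact support in $z$ and compact Fourier support in $x$.

The phase $-\varphi$ is non-characteristic for both equations. Indeed,
\begin{align*}
(i\partial_t+i\partial_z+\Delta)(\psi e^{-i\varphi})&=\big(-2\lambda^2\psi+O(\lambda)\big)e^{-i\varphi},\\
(i\partial_t+\alpha|D|)(\psi e^{-i\varphi})&=\big(2\alpha\lambda\psi+O(1)\big)e^{-i\varphi}.
\end{align*}
Pair \eqref{eq:w} and \eqref{eq:M} with $\lambda^3\psi e^{-i\varphi}$, where $\psi$ vanishes near $t=0$ and $t=t_1$. The right-hand sides contribute $O(\lambda^{-1})$, so $W_-=B_-=0$. Consequently $\lambda^4e^{-i\varphi}m\rightharpoonup\frac12B_+$ and $\lambda^5e^{-i\varphi}\overline w\rightharpoonup0$.

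Now pair \eqref{eq:M} with $\lambda^4\psi e^{i\varphi}$, where $\psi$ vanishes near $t=t_1$. Since $(|D+\lambda e_1|-\lambda)\psi\to D_1\psi$, we obtain, in the weak sense,
\begin{equation}\label{eq:Bplus}
\partial_tB_+=\alpha\partial_{x_1}B_++i\alpha\overline EW_+,\qquad B_+(0)=B_0 .
\end{equation}

To identify $W_+$, we use $w(0)=0$, Duhamel's formula and Galilean invariance. They give
\[
\lambda^5\LR{w,\psi e^{i\varphi}}=-i\lambda^4\LR{F,\Psi^\lambda e^{i\varphi}},
\]
where
\[
\Psi^\lambda(t,x,z)=\int_0^{\lambda(t_1-t)}\big(e^{-i\frac r\lambda\Delta}\psi\big)\Big(t+\frac r\lambda,x+2re_1,z+\frac r\lambda\Big)\,dr .
\]
The functions $e^{-i(r/\lambda)\Delta}\psi$ in this integral form a bounded subset of $\cS(\R^2)$. Hence $\Psi^\lambda$ and its $x$-derivatives are uniformly bounded, and for $t<t_1$ they converge pointwise to $\Psi=\frac12\int_{x_1}^\infty\psi\,dx_1'$ and its derivatives. In particular, $\overline E\Psi^\lambda\to\overline E\Psi$ in $L^2_{t,z}H^4$, and $n\Psi^\lambda$ is bounded in $L^2_{t,z}H^5$. The term $nw$ in $F$ therefore contributes $O(\lambda^{-1/2})$. After four integrations by parts, the term $\eps_\lambda mw$ contributes $O(\eps_\lambda)$. The term $Em$ gives
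\[
W_+=-\frac i4\int_{-\infty}^{x_1}EB_+\,dx_1' .
\]
So \eqref{eq:Bplus} is the equation \eqref{eq:ray}. It is a bounded perturbation of a transport equation on $L^2(\R^3)$, and its weak solutions are unique. Hence $B_+=B$.

Let $w^+(t)=e^{(t-t_1)(i\Delta-\partial_z)}w(t_1)$. We repeat the last computation for $w^+$. The only change is that the $r$-integral starts at $-\lambda t$, and we find
\[
\lambda^5e^{-i\varphi}w^+\rightharpoonup W^+:=-\frac i4\int_\R EB\,dx_1 .
\]
It follows that $e^{-i\varphi}D_1^{k+1}(\eps_\lambda w^+)\to W^+$ in the sense of distributions. By Lemma \ref{lem:schr}(a) and \eqref{eq:weights}, the $L^2_{t,z}L^2_{-2}$ norm of the left-hand side is at most $C\|E^\lambda(t_1)-E(t_1)\|_{L^2_zH^s}$. The function $W^+$ is independent of $x_1$ and supported in $|x_2|\le1$. The claim now follows from weak lower semicontinuity and \eqref{eq:mono}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
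After a rigid motion in $x$, the function $q(x_1)=u(t_0,x_1,0,z_0)$ has an exponent with positive real part. Let $\eps,\gamma,B_*$ be as in Lemma \ref{lem:growth}. Choose $\delta\in(0,1)$ with $t_1=t_0+\delta\le T$ such that
\[
\|u(t,\cdot,x_2,z)-q\|_{L^2(\R)}\le\eps/2\qquad\text{for }t\in[t_0,t_1],\ |x_2|\le\delta,\ |z-z_0|\le\delta .
\]
Let $\theta\in(0,\gamma\delta)$ be small. If $\widetilde N_0=N_0$ has the asserted property, we are done. Otherwise the solution $(E,N)$ with data $(E_0,N_0)$ exists on $[0,T]$, and $\|E-u\|_{L^\infty_{t,z}H^s}<\theta$. By the trace theorem, $\|E(t,\cdot,x_2,z)-q\|_{L^2(\R)}\le\eps$ for the above $t,x_2,z$.

Solve the equation in \eqref{eq:ray} with $B(t_0)=B_*(x_1)\chi(x_2,z)$, where $\chi\ne0$ is supported in $|x_2|,|z-z_0|<\delta$. By \eqref{eq:mono} and Lemma \ref{lem:growth},
\[
\|B(t_1)\|_{L^2}\ge\eps e^{\gamma\delta\alpha}\|B(t_0)\|_{L^2}\ge\eps e^{\gamma\delta\alpha}\|B(0)\|_{L^2}>0 .
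\]
We approximate $B(0)$ and normalise. This gives $B_0\in C_c^\infty$, supported in $|x_2|,|z-z_0|\le\delta$, such that $\|B_0\|_{L^2}=\frac12e^{-\theta\alpha}$ and the corresponding solution satisfies $\|B(t_1)\|_{L^2}\ge\frac\eps4e^{(\gamma\delta-\theta)\alpha}$.

Let $\widetilde N_0=N_0+\lambda^{-k}e^{i\varphi(0)}B_0$, with $\lambda$ large depending on $\alpha$. Then $\|\widetilde N_0-N_0\|_{L^2_zH^k}\le e^{-\theta\alpha}$. For large $\alpha$, Lemma \ref{lem:GO} gives
\[
\|E^\lambda(t_1)-E(t_1)\|_{L^2_zH^s}\gtrsim\alpha^{-\frac12}e^{(\gamma\delta-\theta)\alpha},
\]
with a constant independent of $\alpha$. This difference is supported in $z\in J+t_1$. Hence its $L^\infty_zH^s$ norm exceeds $2\theta$ for large $\alpha$, and so $\|E^\lambda(t_1)-u(t_1)\|_{L^\infty_zH^s}\ge\theta$.
\end{proof}

\appendix

\section{Criteria for the spectral condition}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
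(a) This is a version of the result of \cite{KS03}. For $\mu\ge0$, let $\cV_\mu$ be the Hilbert--Schmidt operator with kernel
\[
|q(r)|^{\frac12}e^{-\frac\mu2(r-r')}1_{r'<r}|q(r')|^{\frac12}.
\]
The substitution $\varrho=\int_{-\infty}^r|q|$ identifies $\cV_0$ with integration on an interval of length $\|q\|_{L^1}$. Therefore $\|\cV_0\|=\frac2\pi\|q\|_{L^1}$. Every bounded solution of \eqref{eq:ZS} satisfies
\[
|q|^{\frac12}|W|\le\tfrac12\cV_0(|q|^{\frac12}|B|),\qquad|q|^{\frac12}|B|\le\tfrac12\cV_0^*(|q|^{\frac12}|W|),
\]
and hence vanishes if $\|q\|_{L^1}<\pi$.

Now let $q\ge0$ and $\|q\|_{L^1}>\pi$. The norm $\|\cV_\mu\|$ is continuous in $\mu$, exceeds $2$ at $\mu=0$, and tends to zero as $\mu\to\infty$. So $\frac14\cV_\mu^*\cV_\mu$ has the eigenvalue $1$ for some $\mu>0$. Its kernel is $q(r)^{1/2}e^{-\mu(r-r'')/2}\kappa_\mu(r,r'')q(r'')^{1/2}$, with $\kappa_\mu$ from \eqref{eq:kappa}. Its powers thus have the same traces as those of the operator in Step 1 of the proof of Lemma \ref{lem:symbol}. Hence \eqref{eq:BS} has a non-zero bounded solution, and $\mu$ is an exponent.

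(b) and (c). We use the inequality of Sz.-Nagy \cite{N41},
\begin{equation}\label{eq:nagy}
\int_\R|q|^4\le\frac9{4\pi^2}\|q\|_{L^1}^2\int_\R|q'|^2 .
\end{equation}
To prove it, we may assume $q>0$ by approximation. Regard $h=q^{3/2}$ as a function of $\varrho\in(0,\|q\|_{L^1})$. Then $\int q^4dr=\int h^2d\varrho$ and $\int(q')^2dr=\frac49\int(\partial_\varrho h)^2d\varrho$. So \eqref{eq:nagy} is Poincar\'e's inequality for $h$, which vanishes at both endpoints.

Applying \eqref{eq:nagy} in both coordinate directions and averaging, we obtain
\[
\|\nabla f\|_{L^2}^2-\frac12\|f\|_{L^4}^4\ge\Big(1-\Big(\frac{3\Theta(f)}{4\pi}\Big)^2\Big)\|\nabla f\|_{L^2}^2 .
\]
A profile as in (c) therefore has $\Theta(f)\ge4\pi/3$, and it is unstable by (a).

In the situation of (b), conservation of mass and energy bounds the slices of $u$ in $H^1$, so $u$ is global. The quantity $\Theta$ is invariant under \eqref{eq:lens}, so the slices of $U$ are bounded in $H^1$ as well. They are defined on bounded intervals and hence have finite $L^4$ norm. The same is then true for the slices of $u$. Stability follows from (a).

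(d) Let $v$ solve the two-dimensional cubic equation with data $E_0(\cdot,z)$. The corresponding slice of the solution with data $e^{ib|x|^2}E_0$ is
\[
\ell^{-1}e^{ib|x|^2/\ell}\,v(t/\ell,x/\ell),\qquad\ell=1+4bt .
\]
Since $t/\ell<1/(4b)$, for large $b$ this slice is global and has finite $L^4$ norm. Moreover, the functions $v(t/\ell)$ stay in a bounded subset of $\cS$ that is independent of $b$ and $z$.

The scaling $q\mapsto\ell q(\ell\,\cdot)$ multiplies the exponents by $\ell$. After this scaling, and with the origin at the point closest to $x=0$, the restriction to a line has the form $e^{ib\ell r^2}q_1(r)$. Here $q_1$ lies in a bounded subset of $\cS(\R)$. Van der Corput's lemma gives $|\kappa_\mu|\lesssim b^{-1/2}$ in \eqref{eq:kappa}, uniformly for $\Re\mu\ge0$. For large $b$, equation \eqref{eq:BS} therefore has no non-zero bounded solution.
\end{proof}

\end{document}
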